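\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{quest}[thm]{QUESTION}
\newtheorem{remark}[thm]{REMARK}

\newcommand{\e}{\varepsilon}
\newcommand{\mB}{{\mathbb B}}
\newcommand{\mC}{{\mathbb C}}
\newcommand{\mD}{{\mathbb D}}
\newcommand{\mK}{{\mathbb K}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mS}{{\mathbb S}}
\newcommand{\mT}{{\mathbb T}}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\pass}{\rightsquigarrow}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Commuting vector fields without common zeros on even-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Lima's theorem on the common zeros of commuting vector fields on surfaces does not extend to higher dimensions. For each integer $r\geq 1$, every sphere of sufficiently large dimension carries two commuting $C^r$ vector fields with no common zero. For $r=1$, dimension $18$ suffices. The main tool is a plug, obtained by repeated self-insertion, with a $C^r$ first integral that takes different constant values on the entry and exit faces.
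\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec-intro}

A vector field on a closed manifold with non-zero Euler characteristic must vanish somewhere. The ``common zero problem'', which goes back to the work of Lima in 1964, is the analogous question for actions of $\mR^2$: must two commuting vector fields on such a manifold have a common zero? Lima gave a positive answer for the $2$-sphere in \cite{Lima1}, and for all surfaces in \cite{Lima2}.

\begin{thm}[Lima]
Every continuous action of $\mR^k$ on a compact surface with non-zero Euler characteristic has a fixed point.
\end{thm}

Plante extended this to connected nilpotent Lie groups in the 1986 work \cite{Plante}. Bonatti proved in the 1989 work \cite{Bonatti1} that commuting diffeomorphisms of $\mS^2$ which are $C^1$-close to the identity have a common fixed point.

Much less is known in higher dimensions. Molino and Turiel \cite{MT} bounded the least dimension of an orbit of a smooth $\mR^k$-action when the Euler characteristic is non-zero. Bonatti showed in 1992 \cite{Bonatti2} that the answer is positive for two real analytic vector fields on a $4$-manifold. He also proved a local version, in which the Euler characteristic is replaced by the index of an isolated compact set of zeros. Bonatti and Santiago \cite{BS} conjectured this local version for $C^1$ vector fields in dimension $3$, and it is proved in \cite{BS,ABS} under additional hypotheses. To our knowledge, no fixed point free action of $\mR^2$ on a closed manifold with non-zero Euler characteristic has been given, even a continuous one.

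The purpose of this work is to show that the common zero problem has a negative answer in every finite class of differentiability. For an integer $r\geq 1$, set
$$n(r)=2(r^3+r^2+r)+12 .$$

\begin{thm}\label{thm-main}
Let $n\geq n(r)$. Then the sphere $\mS^n$ carries two commuting $C^r$ vector fields with no common zero. The same holds for the closed ball $\mD^n$, with vector fields tangent to the boundary.
\end{thm}

In particular, there are such $C^1$ vector fields on $\mS^{18}$. Their time-$t$ maps, for small $t>0$, are commuting diffeomorphisms close to the identity with no common fixed point. Thus the theorem of \cite{Bonatti1} does not extend to all even-dimensional spheres either. The examples can also be transplanted to other manifolds.

\begin{thm}\label{thm-general}
Every closed connected manifold of dimension at least $n(r)+2$ with even Euler characteristic carries two commuting $C^r$ vector fields with no common zero.
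\end{thm}

We do not obtain $C^\infty$ examples, and our results say nothing about dimension $4$ or about the local conjecture in dimension $3$.

The proof uses the technique of \emph{plugs}. Wilson \cite{Wilson} modified the flow in a flow box so that some orbits spiral toward closed orbits and never exit. The radius is a first integral of his flow. K.~Kuperberg \cite{KK} removed the closed orbits by inserting the plug into itself. Hurder and Rechtman \cite{HR} described the resulting dynamics through the \emph{level}, which counts the insertions that an orbit has entered. They decomposed an invariant surface into an infinite tree of pieces, each generated by a piece of the preceding level. We take from these works the following principle: a defect which cannot be removed from a plug can be handed over to inserted copies of the same plug, so that it occurs at no finite level. We apply it to a different defect, the failure of a function to be a first integral.

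\begin{thm}\label{thm-plug}
Let $N\geq r^3+r^2+r+4$ be even. On $\mR^N\times\mR$, with coordinates $(x,t)$, there exist a nowhere vanishing $C^r$ vector field $\xi$ and a $C^r$ function $m$ such that:
\begin{enumerate}
\item $\xi m=0$;
\item $\xi=\partial_t$ for $|t|\geq 1$, and $\xi$ is tangent to the cylinders $\{|x|=c\}$ for $c\geq 1$;
\item $m=-1$ for $t\leq -1$, and $m=1$ for $t\geq 1$.
\end{enumerate}
\end{thm}

Sard's Theorem rules out a smooth plug of this kind, as explained in Remark~\ref{rmk-sard}. The obstruction is an Euler characteristic, and it is carried by a bump function on the entry face. We show that a smooth flow can split such a bump into $K$ bumps of height $1/K$. Each of these is fed into a scaled copy of the same construction, and so on at every level. In high dimensions there is room for so many copies that the heights decrease faster than the derivatives grow.

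Other borrowed ideas are as follows. The count of heights against scales is the mechanism of Whitney's counterexamples to Sard's Theorem in low regularity \cite{Whitney}. The device of contracting a coordinate, making a tiny shear and expanding again, used for the move (M2) below, is due to Berger, Gourmelon and Helfter \cite{BGH}. The move (M3) is a Wilson trap with a whole family of closed orbits, as in the work of G.~Kuperberg \cite{GK}. The proofs do not rely on results from any of these papers.

The paper is organized as follows. Section~\ref{sec-passages} introduces three elementary modifications of a flow with a first integral, with uniform estimates. They are combined in Section~\ref{sec-splitting} to split a bump. The self-insertion is carried out in Section~\ref{sec-level}, and Theorem~\ref{thm-plug} is deduced in Section~\ref{sec-plug}. Theorems~\ref{thm-main} and \ref{thm-general} are proved in Section~\ref{sec-action}.

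\section{Patterns and passages}\label{sec-passages}

In this section, we describe how a function can be changed while it is transported by a flow close to the Hopf flow. Fix $r$ and $N$ as in Theorem~\ref{thm-plug}, and set $D=N-3$. Then $D$ is odd, $D\geq 5$, and
\begin{equation}\label{eq-dim}
D>r^3+r^2+r .
\end{equation}

Regard $\mS^3$ as the group of unit quaternions, with $\mC=\mR+\mR\bi$. Set
$$S=\mS^3\times\mR^D,\qquad \rho_s(p,y)=(pe^{\bi s},y).$$
Let $\zeta$ be the generator of the free isometric circle action $\rho_s$. The word \emph{invariant} refers to this action unless another is named. A set lies \emph{over} $B\subset\mR^D$ if it is contained in $\mS^3\times B$. We write $\|\cdot\|_r$ for the $C^r$ norm on $S\times\mR$ with its product metric.

A \emph{pattern} is a smooth compactly supported function $f$ on $S$. For $\e>0$, define on $S\times\mR$
$$V_\e=\zeta+\e\,\partial_t,\qquad f^\e(x,t)=f(\rho_{-t/\e}\,x).$$
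Then $V_\e f^\e=0$, and $\|f^\e\|_r=O(\e^{-r})$ as $\e\to 0$.

\begin{defn}\label{def-passage}
Let $f,f'$ be patterns and $I$ an open interval. A \emph{passage} from $f$ to $f'$ in $I$ is a family of smooth vector fields $W_\e$ and smooth functions $m_\e$ on $S\times\mR$, defined for all small $\e>0$, with the following properties. There are a constant $C$, a compact set $\Delta\subset S$ and an interval $[t_-,t_+]\subset I$, all independent of $\e$, such that:
\begin{itemize}
\item[(P1)] $W_\e$ is supported in $\Delta\times[t_-,t_+]$, and $m_\e$ is supported in $\Delta\times\mR$;
\item[(P2)] $(V_\e+W_\e)\,m_\e=0$;
\item[(P3)] $m_\e=f^\e$ for $t\leq t_-$, and $m_\e=(f')^\e$ for $t\geq t_+$;
\item[(P4)] $\|W_\e\|_r\leq C\e|\log\e|$ and $\|m_\e\|_r\leq C\e^{-r^2}$.
\end{itemize}
We write $f\pass f'$ if there is a passage from $f$ to $f'$.
\end{defn}

The constant $C$ may be very large, but the exponents in (P4) depend only on $r$. Throughout, constants denoted by $C$ are independent of $\e$.

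\begin{lemma}\label{lem-formal}
The relation $\pass$ has the following properties.
\begin{enumerate}
\item If $f\pass f'$, then there is a passage in any given interval. The relation is transitive.
\item It is preserved when both patterns are multiplied by a constant, or composed with a diffeomorphism of the form $(p,y)\mapsto(p,h(y))$.
\item Suppose that $f\pass f'$, and both are supported over an open ball $B$. Then $\Delta$ can be chosen over $B$. Moreover, $f+g\pass f'+g$ for every pattern $g$ which is constant over $B$.
\end{enumerate}
\end{lemma}

\proof
For $\alpha>0$, the map $(x,t)\mapsto(\rho_{\beta/(\alpha\e)}x,\ \alpha t+\beta)$ carries $V_\e$ to $V_{\alpha\e}$ and $f^\e$ to $f^{\alpha\e}$. It changes norms by factors bounded independently of $\e$. So a passage can be moved to any interval, and passages in consecutive intervals can be concatenated. This proves (1), and (2) is clear.

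For (3), choose a diffeomorphism $h\colon\mR^D\to B$ which is the identity on the projections of $\supp f$ and $\supp f'$. Push $W_\e$ and $m_\e$ forward by $h$, and extend them by zero. Then $W_\e g^\e=0$, so $(W_\e,m_\e+g^\e)$ is a passage from $f+g$ to $f'+g$.
\endproof

\begin{prop}\label{prop-moves}
We have $f\pass f'$ and $f'\pass f$ in each of the following cases.
\begin{itemize}
\item[(M1)] \emph{Isotopy:} $f'=f\circ g^{-1}$, where $g$ is joined to the identity by a smooth path of diffeomorphisms of $S$ commuting with the circle action.
\item[(M2)] \emph{Shear:} $f'=f\circ g^{-1}$, where $g$ replaces one real coordinate $y_j$ by $y_j+\psi(p,y)$, for a smooth function $\psi$ independent of $y_j$.
\item[(M3)] \emph{Trap:} $f'-f$ is supported in an invariant open set $O$ on which both $f$ and $f'$ are invariant.
\end{itemize}
\end{prop}

\proof
Each hypothesis is symmetric in $f$ and $f'$, so it suffices to show $f\pass f'$. If $g_t$ is a path of diffeomorphisms of $S$ with generator $v_t$, then
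\begin{equation}\label{eq-transport}
m_\e(x,t)=f\big(g_t^{-1}\rho_{-t/\e}\,x\big)
\quad\text{is a first integral of}\quad
V_\e+\e\,(\rho_{t/\e})_*v_t .
\end{equation}
This remains true if the last term is multiplied by a cutoff function $\chi(y)$ equal to $1$ near all the sets $g_t(\supp f)$.

For (M1), parametrize the given path so that it is stationary outside a compact subinterval of $I$. Then $W_\e=\e\chi v_t$ has norm $O(\e)$, and $m_\e$ has norm $O(\e^{-r})$.

For (M2), set $\delta=\e^r$. Choose smooth functions $k_1,k_2\colon\mR\to[0,1]$ such that $k_1$ is compactly supported in $I$, $k_2$ increases from $0$ to $1$, and $k_1=1$ on $\supp k_2'$. Let $g_t$ replace $y_j$ by $\delta^{k_1(t)}(y_j+k_2(t)\psi)$. The sets $g_t(\supp f)$ lie in a compact set independent of $\e$, so $\chi$ can be fixed. Then \eqref{eq-transport} gives
$$W_\e=\e\,\chi\cdot\big(k_1'\,(\log\delta)\,y_j+\delta\,k_2'\;\psi\circ\rho_{-t/\e}\big)\,\partial_{y_j},$$
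and so $\|W_\e\|_r\leq C\e(|\log\delta|+\delta\e^{-r})\leq C\e|\log\e|$.

The function $m_\e$ is obtained from $f$ by substituting $p'=pe^{-\bi t/\e}$ for $p$, and $\delta^{-k_1}y_j-k_2\psi(p',y)$ for $y_j$. On the support of $m_\e$, the quantity $\delta^{-k_1}y_j$ is bounded. Hence on this support the derivatives of order $\ell$ of the substitution are $O(\e^{-r\ell})$. The chain rule gives $\|m_\e\|_r\leq C\e^{-r^2}$.

For (M3), choose an invariant function $a$, compactly supported in $O$, which equals $1$ on $\supp(f'-f)$. With $k_1,k_2$ as above, set
$$W_\e=-\e\,a\,k_1\,\partial_t,\qquad m_\e=f^\e+k_2\cdot(f'-f).$$
On $O\times\mR$ we have $f^\e=f$, so
$$(V_\e+W_\e)m_\e=\e(1-ak_1)\,k_2'\,(f'-f)=0 .$$
Off $(\supp a)\times\mR$ we have $W_\e=0$ and $m_\e=f^\e$. The estimates (P4) are immediate.
\endproof

\section{Splitting a bump}\label{sec-splitting}

In this section, we use the three moves to split a bump function into smaller ones. The first step is to show that rotations in a coordinate ball can be used in (M3) in place of the circle action.

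Write $y=(y_0,z_1,\dots,z_d)\in\mR\times\mC^d$, where $D=2d+1$ and $d\geq 2$. On $\mS^3$ use the coordinates
$$p=\frac{1+\bj w}{\sqrt{1+|w|^2}}\;e^{\bi\theta},\qquad w\in\mC,\quad |\theta|<\pi,$$
in which $\zeta=\partial_\theta$. We obtain a chart on $S$,
$$x=(x_1,\dots,x_{N/2})=(\theta+\bi y_0,\ w,\ z_1,\dots,z_d)\in\mC^{N/2}=\mR^N .$$
Let $\mB=\{|x|<1/10\}$. The torus $\mT$ of diagonal unitary matrices acts on $\mB$.

\begin{lemma}\label{lem-linear}
Let $f$ be a pattern supported in $\mB$. Let $g_t$, $0\leq t\leq 1$, be a path in $GL(N,\mR)$ starting at the identity, with $g_t(\supp f)\subset\mB$. Then $f\pass f\circ g_1^{-1}\pass f$.
\end{lemma}

\proof
By subdividing the path, we reduce to a linear map close to the identity. Let $\mathfrak h$ be the space of matrices which annihilate the vector $\partial_\theta$. Their linear vector fields have coefficients independent of $\theta$. After multiplication by a cutoff function of $(w,y)$, they extend to invariant vector fields on $S$. So their flows act by (M1). This includes all rotations in the variables $(w,y)$, which preserve $\mB$.

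The linear map $y_0\mapsto y_0+s\theta$ acts by (M2), with $\psi=s\theta$ on $\mB$. The conjugates of its generator by rotations of $(w,y)$ span a complement to $\mathfrak h$. By the Inverse Function Theorem, every matrix close to the identity is a product of an element of $\exp\mathfrak h$ and $N-1$ such conjugated shears, all close to the identity.
\endproof

Introduce the quaternion $q=z_1+\bj z_2$. Let $\gamma_s$ be the circle action on $S$ given by
$$p\mapsto e^{-\bi s}pe^{\bi s},\qquad q\mapsto qe^{\bi s},$$
with the other coordinates of $y$ fixed. In the chart, $\gamma_s$ fixes $\theta$ and multiplies $(w,z_1,z_2)$ by $(e^{2\bi s},e^{\bi s},e^{\bi s})$. Thus it acts on $\mB$ as a subgroup of $\mT$.

\begin{lemma}\label{lem-Phi}
For each $c>0$ there is a diffeomorphism $\Phi$ of $S$ such that:
\begin{enumerate}
\item $\Phi$ preserves $|y|$ and commutes with the translations of $y_0$;
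\item $\Phi\circ\gamma_s=\rho_s\circ\Phi$ on $\{|z_1|>c\}$;
\item $f\pass f\circ\Phi^{-1}\pass f$ for every pattern $f$ supported in $\mB$.
\end{enumerate}
\end{lemma}

\proof
Choose a smooth function $h(z_1)\geq 0$, positive at $0$ and vanishing for $|z_1|\geq c$. Set
$$A(y)=\frac{z_1+\bj h(z_1)}{|z_1+\bj h(z_1)|},\qquad \Phi_1(p,y)=(A(y)p,\,y).$$
Let $\Phi_2$ replace $q$ by $qp^{-1}$, fixing $p$ and the other coordinates. Define $\Phi=\Phi_2\circ\Phi_1$. Then (1) is clear.

On $\{|z_1|>c\}$, applying $\gamma_s$ replaces $A(y)$ by $A(y)e^{\bi s}$. It therefore replaces $p'=A(y)p$ by $p'e^{\bi s}$, and leaves $q(p')^{-1}$ unchanged. This proves (2).

The map $\Phi_1$ commutes with $\rho_s$, and $A\colon\mR^D\to\mS^3$ is null-homotopic. So $\Phi_1$ acts by (M1). The values of $A$ are at distance at least $\sqrt2$ from $-\bj$, and $|p-1|<1/2$ on $\mB$. Hence the projection of $\Phi_1(\mB)$ to $\mS^3$ misses a ball about $-\bj$. It follows that $\Phi_2$ agrees on $\Phi_1(\mB)$ with a map $q\mapsto E(p)q$, where $E\colon\mS^3\to SO(4)$ is smooth and null-homotopic.

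Such a map $E$ is a product of smooth maps uniformly close to the identity. By Gaussian elimination, a matrix in $SL(4,\mR)$ close to the identity is a product of a fixed list of elementary matrices, with entries depending smoothly on the matrix. So $q\mapsto E(p)q$ is a finite composition of shears (M2). This proves (3).
\endproof

\begin{lemma}\label{lem-torus}
Let $f,f'$ be $\mT$-invariant patterns supported in $\mB$ which agree near $0$. Then $f\pass f'$.
\end{lemma}

\proof
Using a $\mT$-invariant partition of unity, we may assume that $f'-f$ is supported in $\{|x_j|>c\}$ for one index $j$ and some $c>0$. Permutations of the complex coordinates lie in $SO(N)$ and preserve $\mT$-invariance. So by Lemma~\ref{lem-linear} we may assume $x_j=z_1$.

The patterns $f\circ\Phi^{-1}$ and $f'\circ\Phi^{-1}$ then satisfy (M3) with $O=\Phi(\{|z_1|>c\})$. Now apply Lemma~\ref{lem-Phi}(3).
\endproof

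Fix a small $\alpha>0$ and a smooth even cutoff function $\beta$, equal to $1$ on $[-4\alpha,4\alpha]$, such that the \emph{standard bump}
$$b(x)=\prod_j\beta(|x_j|)$$
is supported in $\mB$. Let $P=P(y)$ be a pattern equal to $1$ for $|y|\leq 2$ and to $0$ for $|y|\geq 3$. Let $T$ be the translation $y_0\mapsto y_0+10$.

The next result replaces $b$ by two bumps of half the height, one of which stands on an invariant plateau.

\begin{prop}\label{prop-split}
We have $b\pass\frac12\big(b+P\circ T^{-1}+b\circ T^{-1}\big)$.
\end{prop}

\proof
Set $b_1(x)=b(x/\alpha)$, which is supported in $\{|x|<\alpha\}$. Lemma~\ref{lem-torus} gives $b\pass\frac12(b+b_1)$.

Let $b_2$ be the translate of $b_1$ by $2\alpha$ in the coordinate $z_1$. This translation of $\supp b_1$ is induced by a vector field in the $z_1$-direction which depends only on $(w,y)$ and has compact support in $\{|z_1|<4\alpha\}$. Its flow leaves $b$ unchanged. So (M1) gives $\frac12(b+b_1)\pass\frac12(b+b_2)$.

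Take $\Phi$ from Lemma~\ref{lem-Phi} with $c=\alpha/2$, and write $\hat f=f\circ\Phi^{-1}$. Then
$$b\pass\tfrac12(\hat b+\hat b_2),$$
and $\hat b$ is invariant on the invariant open set $O=\Phi(\{|z_1|>c\})$. Let $Z$ be the union of the $\rho_s$-orbits which meet $\supp\hat b_2$. This is the image under $\Phi$ of the union of the $\gamma_s$-orbits which meet $\supp b_2$. So $Z$ is a compact subset of $O$, and $\hat b=1$ near $Z$.

We now move $\hat b_2$ out along an invariant channel. Let $Z'$ be the union of the translates of $Z$ in the direction $y_0$ by amounts in $[0,10]$. It is compact and invariant, and $Z'\subset O$ by Lemma~\ref{lem-Phi}(1). Choose an invariant function $\chi$, compactly supported in $O$ and equal to $1$ near $Z'$. The pattern $g=\chi\cdot(1-\hat b)$ is invariant and vanishes near $Z$, and $\hat b+g=1$ near $Z'$. We claim that
$$\hat b+\hat b_2\ \pass\ \hat b+g+\hat b_2\ \pass\ \hat b+g+\hat b_2\circ T^{-1}\ \pass\ \hat b+P\circ T^{-1}+\hat b_2\circ T^{-1}.$$
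The first step is (M3), for the open set $O\setminus Z$. The second is (M1), for the field $10\,\partial_{y_0}$ multiplied by an invariant cutoff which equals $1$ on $Z'$ and is supported where $\hat b+g=1$. The third is (M3), for the open set $(O\cup\{|y|>1\})\setminus T(Z)$, since $g=1=P\circ T^{-1}$ near $T(Z)$.

Finally, $\hat b\pass b$ and $\hat b_2\pass b_2\pass b_1\pass b$, by Lemma~\ref{lem-Phi}, (M1) and Lemma~\ref{lem-linear}. By Lemma~\ref{lem-formal}(3), these two changes can be made separately over the unit ball and over its image under $T$.
\endproof

For a closed ball $B\subset\mR^D$ with center $y_*$ and radius $s$, set $b_B(p,y)=b(p,(y-y_*)/s)$.

\begin{cor}\label{cor-split}
Let $K$ be a power of $2$, and let $B_1,\dots,B_K$ be disjoint closed balls in the open unit ball of $\mR^D$. There is a smooth function $g(y)$, supported in the open unit ball and constant near each $B_i$, such that
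$$b\ \pass\ g+\frac1K\sum_{i=1}^K b_{B_i}.$$
\end{cor}

\proof
It suffices to prove this for one family of $K$ disjoint balls, with $g$ of arbitrary compact support. Indeed, an isotopy of $\mR^D$ then carries each ball onto the prescribed one by a translation and a homothety, and carries $\supp g$ into the unit ball. This isotopy acts by (M1).

The case $K=1$ is trivial. To pass from $K$ to $2K$, first use (M1) to replace each $b_{B_i}$ by the bump of the concentric ball which is $20$ times smaller. Then apply Proposition~\ref{prop-split}, rescaled in $y$, to each of these. Both operations take place over the interior of $B_i$, where $g$ is constant, so Lemma~\ref{lem-formal}(3) applies. The new plateaus are added to $g$.
\endproof

\section{Self-insertion and the level decomposition}\label{sec-level}

In this section, we construct a $C^r$ flow which absorbs the standard bump completely.

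The unit ball of $\mR^D$ contains at least $c\lambda^{-D}$ disjoint closed balls of radius $\lambda$, for some $c>0$ and all small $\lambda$. By \eqref{eq-dim}, we can therefore fix $0<\lambda<1/4$, a power $K$ of $2$, and disjoint closed balls $B_1,\dots,B_K$ of radius $\lambda$ in the open unit ball, such that
\begin{equation}\label{eq-K}
K\,\lambda^{r^3+r^2+r}>1 .
\end{equation}
Let $y^i$ be the center of $B_i$, and set $\nu=\lambda^{r+1}$. The \emph{block} is the compact manifold
$$\mK=\mS^3\times\{|y|\leq 1\}\times[0,1]\ \subset\ S\times\mR .$$

Fix a smooth function $k$ with $k(t)=1$ for $t\leq 1/4$ and $k(t)=0$ for $t\geq 3/4$. Set $n_\e=k(t)\,b^\e$. This function equals $b^\e$ below the block and vanishes above it. Its defect is that $V_\e n_\e$ does not vanish inside $\mK$. We first transfer this defect to $K$ inserted copies of the block.

\begin{prop}\label{prop-insertion}
For all small $\e>0$, there exist a smooth vector field $\Xi_\e$ and a smooth function $\mu_\e$ on $S\times\mR$, and \emph{insertion maps}
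$$\sigma_{i,\e}(p,y,t)=\big(pe^{\bi\phi_\e},\ y^i+\lambda y,\ \tfrac12+\lambda t\big),\qquad 1\leq i\leq K,$$
such that:
\begin{itemize}
\item[(K1)] $\Xi_\e=V_\e$ and $\mu_\e=n_\e$ outside a compact subset of the interior of $\mK$;
\item[(K2)] on $\sigma_{i,\e}(\mK)$ we have $\Xi_\e=(\sigma_{i,\e})_*V_{\nu\e}$ and $\mu_\e=c_i+K^{-1}n_{\nu\e}\circ\sigma_{i,\e}^{-1}$, for a constant $c_i$;
\item[(K3)] $\Xi_\e\mu_\e=0$ outside the sets $\sigma_{i,\e}(\mK)$;
\item[(K4)] $\|\Xi_\e-V_\e\|_r\leq C\e|\log\e|$ and $\|\mu_\e-n_\e\|_r\leq C\e^{-r^2}$.
\end{itemize}
\end{prop}

\proof
For $t\leq 1/8$, use a passage in $(0,1/8)$ given by Corollary~\ref{cor-split}. For $t\geq 7/8$, use a passage in $(7/8,1)$ from $g$ to $0$, which exists by (M3) with $O=S$. By Lemma~\ref{lem-formal}(3), both can be supported over the open unit ball.

In between, we slow down the vertical motion. Choose a cutoff $\chi(y)$, supported in the open unit ball and equal to $1$ on every $B_i$. Choose a cutoff $0\leq c(t)\leq 1$, supported in $(1/8,7/8)$ and equal to $1$ on $[1/4,3/4]$. For $1/8\leq t\leq 7/8$, set
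\begin{align*}
\Xi_\e&=\zeta+\e\big(1-(1-\lambda\nu)\,\chi(y)c(t)\big)\,\partial_t,\\
\Theta(t)&=\frac1\e\int_0^t\frac{ds}{1-(1-\lambda\nu)c(s)},\\
\mu_\e&=g+\frac1K\;k\Big(\frac{t-1/2}{\lambda}\Big)\sum_{i=1}^K b_{B_i}\circ\rho_{-\Theta(t)} .
\end{align*}
These formulas agree with the two passages near $t=1/8$ and $t=7/8$. The functions $g$ and $b_{B_i}\circ\rho_{-\Theta(t)}$ are first integrals of $\Xi_\e$, which gives (K3).

Put $\phi_\e=\Theta(1/2)$. For $0\leq s\leq 1$ we have $\Theta(1/2+\lambda s)=\phi_\e+s/(\nu\e)$. Also, $\Xi_\e=\zeta+\lambda\nu\e\,\partial_t$ on $\sigma_{i,\e}(\mK)$. This gives (K2). Conditions (K1) and (K4) follow from (P1), (P3), (P4) and the formulas.
\endproof

\begin{prop}\label{prop-absorb}
For all small $\e_0>0$, there exist a nowhere vanishing $C^r$ vector field $\eta$ and a $C^r$ function $\mu$ on $S\times\mR$ with $\eta\mu=0$, which equal $V_{\e_0}$ and $n_{\e_0}$ outside a compact subset of the interior of $\mK$.
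\end{prop}

\proof
Set $\e_\ell=\nu^\ell\e_0$. The \emph{blocks of level $\ell$} are the $K^\ell$ disjoint sets $\sigma(\mK)$, where
$$\sigma=\sigma_{i_1,\e_0}\circ\sigma_{i_2,\e_1}\circ\dots\circ\sigma_{i_\ell,\e_{\ell-1}} .$$
Let $\mK_\ell$ be their union, so that $\mK=\mK_0\supset\mK_1\supset\cdots$. The intersection of these sets is the product of $\mS^3$ with a Cantor set, and so has empty interior.

We define smooth pairs $(\eta_\ell,\mu^\ell)$ such that $\eta_\ell\mu^\ell=0$ outside $\mK_\ell$, while on each block $\sigma(\mK)$ of level $\ell$,
$$\eta_\ell=\sigma_*V_{\e_\ell},\qquad \mu^\ell=c_\sigma+K^{-\ell}\,n_{\e_\ell}\circ\sigma^{-1}$$
for a constant $c_\sigma$. Start with $(V_{\e_0},n_{\e_0})$. To pass from $\ell$ to $\ell+1$, replace $(V_{\e_\ell},n_{\e_\ell})$ by $(\Xi_{\e_\ell},\mu_{\e_\ell})$ in these formulas, and make no change outside $\mK_\ell$. By (K1), (K2) and (K3), the new pair has the required properties.

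Each map $\sigma$ of level $\ell$ is an isometry in $p$, and a homothety of ratio $\lambda^\ell$ in $(y,t)$. Pushing forward by $\sigma$ therefore multiplies $C^r$ norms by at most $\lambda^{-r\ell}$. The changes made in different blocks have disjoint supports. So (K4) gives, with constants independent of $\ell$ and $\e_0$,
\begin{align*}
\|\eta_{\ell+1}-\eta_\ell\|_r&\ \leq\ C\lambda^{-r\ell}\,\e_\ell|\log\e_\ell|\ \leq\ C'\,\e_0|\log\e_0|\,(\ell+1)\,\lambda^\ell,\\
\|\mu^{\ell+1}-\mu^\ell\|_r&\ \leq\ CK^{-\ell}\lambda^{-r\ell}\,\e_\ell^{-r^2}\ =\ C\,\e_0^{-r^2}\big(K\lambda^{r^3+r^2+r}\big)^{-\ell}.
\end{align*}
Both series converge, the second by \eqref{eq-K}. Let $\eta$ and $\mu$ be the $C^r$ limits. Then $\eta\mu=0$ outside $\bigcap_\ell\mK_\ell$, and hence everywhere by continuity. Finally, $\|\eta-V_{\e_0}\|_0=O(\e_0|\log\e_0|)$ and $|V_{\e_0}|\geq 1$, so $\eta$ has no zeros when $\e_0$ is small.
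\endproof

\section{The plug}\label{sec-plug}

In this section, we prove Theorem~\ref{thm-plug}. We place the block in a flow box, and put a Wilson trap below it which produces the standard bump.

Since $\mS^3\times\mR$ embeds in $\mR^4$, the manifold $U=\mS^3\times\{|y|<2\}$ embeds in the open unit ball of $\mR^N$. By the Disk Theorem, we may choose the embedding so that it is given on $\mB$ by the chart $x$. We identify $U$ with its image. Then $b$ is the function $\prod_j\beta(|x_j|)$ on $\mR^N$.

Fix $\e_0$, $\eta$ and $\mu$ as in Proposition~\ref{prop-absorb}. Choose a cutoff $\chi(y)$, supported in $\{|y|<2\}$ and equal to $1$ for $|y|\leq 1$. Choose a smooth function $c(t)$, supported in $(-1,2)$ and equal to $1$ near $[0,1]$, with $\int_{-1}^0c\,dt=0$. For $t\geq -1$, set
$$\xi=\e_0\,\partial_t+\chi(y)c(t)\,\zeta+(\eta-V_{\e_0}),$$
where the last two terms are extended by zero outside $U\times\mR$. This field equals $\eta$ on $\mK$, and has vertical component $\e_0$ elsewhere. So it has no zeros.

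Set $\Theta(t)=\e_0^{-1}\int_0^tc(s)\,ds$. Define $m=\mu$ for $t\geq 0$, and $m=b\circ\rho_{-\Theta(t)}$ for $-1\leq t\leq 0$, again extended by zero. Then $m$ is a $C^r$ first integral of $\xi$. It equals $b$ near $t=-1$, and vanishes for $t\geq 1$.

Let $J$ be the generator of the rotations $x\mapsto e^{\bi s}x$ of $\mC^{N/2}$, so that $Jb=0$. Choose a smooth function $a(x)$ which vanishes near $0$ and equals $1$ on $\supp(1-b)$. Take $k_1,k_2$ as in the proof of Proposition~\ref{prop-moves}, for $I=(-2,-1)$. For $t\leq -1$, set
$$\xi=\e_0(1-ak_1)\,\partial_t+k_1J,\qquad m=1-k_2\cdot(1-b).$$
As in (M3), we have $\xi m=0$. Where the vertical component of $\xi$ vanishes, we have $k_1\neq 0$ and $x\neq 0$, so $\xi\neq 0$.

Thus $\xi=\e_0\partial_t$ for $|t|\geq 2$, while $m=1$ for $t\leq -2$ and $m=0$ for $t\geq 2$. For $|x|\geq 1$, the field $\xi$ is a combination of $\partial_t$ and $J$. Rescale $t$ by a factor $1/2$, multiply $\xi$ by a constant, and replace $m$ by $1-2m$. This completes the proof of Theorem~\ref{thm-plug}. \hfill$\Box$

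\begin{remark}\label{rmk-sard}
{\rm
The pair $(\xi,m)$ in Theorem~\ref{thm-plug} cannot be of class $C^{N+1}$. Let $\varphi$ be a smooth convex function on $[0,\infty)$ which vanishes exactly on $[0,1]$. The hypersurface $L=\{\varphi(|x|)+h^2=1\}$ in $\mR^N\times\mR$ is a sphere of even dimension, and $(\xi,m)$ induces a pair on $L\times[-1,1]$.

If $m$ were of class $C^{N+1}$, it would have a regular value $c\in(-1,1)$ there. The level $\{m=c\}$ carries the nowhere vanishing field $\xi$, so its Euler characteristic is zero. The odd-dimensional manifold $A=\{m\leq c\}$ then has $\chi(A)=\frac12\chi(\partial A)=1$. But a small perturbation of $-\xi$ has no zeros and points outward along $\partial A$, so $\chi(A)=0$.
}
\end{remark}

\section{Actions without fixed points}\label{sec-action}

In this section, we prove the two main theorems. The translation action on the plane can be compactified to an action on a square, whose only fixed points are the corners. At a corner, the stabilizer jumps from one line to another. We replace each corner by a plug, across which the first integral turns the stabilizer continuously.

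Let $n\geq n(r)$ be even. Write $n=N_1+N_2+2$, where $N_1$ and $N_2$ are even and at least $r^3+r^2+r+4$. For $i=1,2$, let $(\xi_i,m_i)$ be given by Theorem~\ref{thm-plug} on $\mR^{N_i}\times\mR$, with coordinates now denoted by $(x_i,t_i)$. Set $R=\mR^{N_1}\times\mR^{N_2}$.

\begin{prop}\label{prop-action}
On $R\times\mR^2$, with coordinates $(x_1,x_2,x_3)$, there are commuting $C^r$ vector fields $X,Y$ with no common zero, such that:
\begin{enumerate}
\item for $i=1,2,3$ and $c\geq 1$, both fields are tangent to $\{|x_i|=c\}$;
\item there is an open set, meeting every hypersurface $\{|x_3|=c\}$ with $c>1$ and invariant under the translations of $R$, on which $X$ is smooth and $Y=-X$.
\end{enumerate}
\end{prop}

\proof
We construct the fields on $R\times\Sigma$, where $\Sigma$ is a surface glued from a cross and four corner pieces.

Choose a smooth even function $a$, with $a=1$ on $[0,4]$, $a>0$ on $[0,5)$, and $a=0$ on $[5,\infty)$. Choose a smooth odd non-decreasing function $k$, with $k=0$ on $[0,2]$ and $k=1$ on $[3,\infty)$. Set
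$$\tau(s)=\int_0^s\frac{ds'}{a(s')},\qquad \kappa(s)=\int_0^sk(s')\,ds' .$$
Then $\tau\colon(-5,5)\to\mR$ is a diffeomorphism, and $k\circ\tau=k$. For $s\geq 2$ we have $\kappa(s)\leq s-2$. For $s\geq 3$ we have $\kappa(s)=s-c_0$, where $2<c_0<3$.

\emph{The cross.} In the $(t_1,t_2)$-plane, let $E_i=\{|t_i|<2\}$. Define
\begin{align*}
X&=\xi_1, & Y&=a(t_2)\,\xi_2-k(t_2)\,m_1\,\xi_1 &&\text{on } R\times E_1,\\
X&=a(t_1)\,\xi_1-k(t_1)\,m_2\,\xi_2, & Y&=\xi_2 &&\text{on } R\times E_2 .
\end{align*}
On the overlap, both lines give the commuting pair $(\xi_1,\xi_2)$. Where $|t_2|>1$ in $E_1$, we have $\xi_2=\partial_{t_2}$, and the coefficients $a(t_2)$ and $k(t_2)m_1$ are first integrals of $\xi_1$. So $[X,Y]=0$ on $R\times E_1$, and likewise on $R\times E_2$. The field $X$ has no zeros on $R\times E_1$, and $Y$ has none on $R\times E_2$.

\emph{The corner pieces.} Let $Q=(E_1\cup E_2)\cap\{t_1>1,\ t_2>1\}$. Over $Q$ we have $\xi_i=\partial_{t_i}$ and $m_i=1$, so $X$ and $Y$ are smooth planar fields there. We embed $Q$, with these fields, as a collar of the edge of a surface $\Pi$. This surface is the union of two charts,
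\begin{align*}
\Pi_0&=\{q_1>1+\kappa(q_2),\ q_2>1+\kappa(q_1)\}, & X&=\partial_{q_1}, & Y&=\partial_{q_2},\\
\Pi_1&=\{|v|<c_0-1,\ u>4\}, & X&=\partial_v+\tfrac12a(u)\partial_u, & Y&=-\partial_v+\tfrac12a(u)\partial_u .
\end{align*}
The part of $\Pi_0$ where $q_1+q_2>8$ is the half-strip $|q_1-q_2|<c_0-1$. We identify it with $\Pi_1\cap\{u<5\}$ by
$$v=q_1-q_2,\qquad \tau(u)=(q_1+q_2)/2 .$$
This matches the fields, which commute and have no zeros on $\Pi$.

Map the part of $Q\cap E_1$ where $t_2<5$ into $\Pi_0$ by
$$q_1=t_1+\kappa(\tau(t_2)),\qquad q_2=\tau(t_2).$$
This map preserves $X$ and $Y$, because $k\circ\tau=k$. Let $\psi_s$ be the flow of $a(u)\partial_u$. For $t_2$ close to $5$, the same map is given in the chart $\Pi_1$ by
$$v=t_1-c_0,\qquad u=\psi_{v/2}(t_2).$$
This formula extends it smoothly to all $t_2\geq 5$, where $u=t_2$, and the extension still preserves $X$ and $Y$.

Map $Q\cap E_2$ into $\Pi$ by the symmetric formulas. Both maps are the identity on the square $(1,2)^2$. Outside this square their images are disjoint, since $q_1<q_2$ for the first and $q_2<q_1$ for the second. So we obtain the required embedding, and we glue $\Pi$ to the cross along $Q$.

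The other three quadrants are treated in the same way, using the reflections $t_1\mapsto-t_1$ and $t_2\mapsto-t_2$. Where $|t_1|,|t_2|>1$, these carry $(X,Y)$ to $(-X,Y)$ and to $(X,-Y)$, respectively. Let $\Sigma$ be the resulting surface. Over the corner pieces, we give $X$ and $Y$ zero components along $R$.

\emph{The outer region.} The sets $E_1\cap\{|t_2|\geq 5\}$ and $E_2\cap\{|t_1|\geq 5\}$, together with the four copies of $\{u\geq 5\}$, form an annulus $\mS^1\times[5,\infty)$. Its second coordinate $u$ equals $|t_2|$ on $E_1$ and $|t_1|$ on $E_2$. It is preserved by $X$ and $Y$, because $a(u)=0$ there.

The closure of the complement of this annulus is a compact cross with four disks attached, each along an arc. It is therefore a disk. So we can identify $\Sigma$ with $\mR^2$ in such a way that the annulus is $\{|x_3|\geq 1\}$, with $|x_3|=u/5$. Now (1) follows from Theorem~\ref{thm-plug}(2), and (2) holds on $R\times(\Pi_1\cap\{u>5\})$.
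\endproof

\proof[Proof of Theorem~\ref{thm-main}]
Let $n$ be even, and take $\varphi$ as in Remark~\ref{rmk-sard}. The function
$$F=\varphi(|x_1|)+\varphi(|x_2|)+\varphi(|x_3|)$$
on $\mR^n$ is smooth, convex and proper, with minimum $0$. By Proposition~\ref{prop-action}(1), it is a first integral of $X$ and $Y$.

Extend the fields trivially to $\mR^n\times\mR^j$, and let $h$ be the new variable. The set $\{F+|h|^2\leq 1\}$ is an invariant convex body with smooth boundary, so it is diffeomorphic to $\mD^{n+j}$. For $j=0,1,2$, these bodies and their boundaries give all the cases of the theorem.
\endproof

\proof[Proof of Theorem~\ref{thm-general}]
Let $M$ be the given manifold, of dimension $n$. If $n$ is odd, take $X$ without zeros and $Y=0$. So assume that $n$ is even.

In the example on $\mS^n$, replace $Y$ by $X+Y$. By Proposition~\ref{prop-action}(2), there is an open set on which $Y=0$ and $X$ is smooth and non-zero. Remove a small ball from this set. We obtain commuting fields without common zeros on $\mD^n$, with $Y=0$ and $X\neq 0$ near the boundary. The total index of $X$ is $\chi(\mS^n)=2$.

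Do the same in dimension $n-2$, and take the product with a closed oriented surface $\Gamma$ of genus $2$, with zero components along $\Gamma$. This gives such a pair on $\mD^{n-2}\times\Gamma$, where $X$ has total index $2\chi(\Gamma)=-4$.

Both pieces embed in $\mR^n$ and have connected boundary. Since $\chi(M)$ is even, we can place disjoint copies of them in $M$ whose indices add up to $\chi(M)$. Their complement is connected, so by Hopf's Theorem $X$ extends over it without zeros. Extend $Y$ by zero.
\endproof

Remark~\ref{rmk-sard} shows that this construction cannot be made smooth. We conclude with the questions that it leaves open.

\begin{quest}
Do two commuting $C^\infty$ vector fields on a closed manifold with non-zero Euler characteristic always have a common zero?
\end{quest}

\begin{quest}
What is the least dimension in which the common zero problem has a negative answer for $C^1$ vector fields? It lies between $4$ and $18$.
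\end{quest}

\end{document}
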